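# Min-max for the Legendrian Area without Viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract:** *Rivière's min-max theorem states that a positive width of the area, among Legendrian immersions of a closed surface into a closed Sasakian 5-manifold, is attained by a weakly conformal Hamiltonian stationary map with a bounded integer multiplicity. We give a short proof, without penalisation, which also shows that the multiplicity is one. It covers every admissible family of spheres and, in any genus, every admissible family with finitely many parameters. It does not cover the remaining families in positive genus. An example shows that this case needs an argument which the original proof does not supply either.*

**Math. Class.** 53D12, 49Q05, 58E12

## I. Introduction

### I.1 Foreword

Let $(N,g,\alpha)$ be a closed connected Sasakian 5-manifold, isometrically embedded in $\mathbb R^Q$. Let $R$ be its Reeb field and $J$ the complex structure of $H=\ker\alpha$, so that $d\alpha=2g(J\cdot,\cdot)$ on $H$. The vector fields whose flows preserve $H$ are
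$$X_h=J\nabla^Hh+2hR .$$
Such a flow changes the area element of a Legendrian plane $P$ at the rate $\operatorname{div}_PX_h$. Since $R$ is Killing and orthogonal to $P$, the term $2hR$ does not contribute to this rate. Its sign, which is opposite in [R1], is therefore immaterial in Theorem 1.

Multiplying $X_h$ by a cut-off function on the surface destroys the constraint. One may, however, apply $X_h$ to a part of the surface whose boundary avoids the support of $h$. The problem is to obtain compactness from these variations.

### I.2 Earlier work

The variational problem goes back to Oh [Oh]. Schoen and Wolfson [SW] constructed minimisers and proved the first density estimates. Rivière [R2] found an explicit almost monotonicity formula, and in [R1] combined it with his viscosity method [R3], as refined by Pigati [Pi], to treat min-max problems. Pigati and Rivière [PR2] then proved the regularity of the resulting objects, quoting [R1] for existence. We know of no other existence proof.

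### I.3 Main result

Let $\Sigma$ be a closed connected oriented surface, and let $\mathfrak M$ be the space of Legendrian $W^{2,4}$ immersions $\Sigma\to N$. A family $\mathcal A$ of subsets of $\mathfrak M$ is *admissible* if it is invariant under isotopies of $\mathfrak M$ starting at the identity. Its width is
$$\beta=\inf_{A\in\mathcal A}\ \sup_{u\in A}\operatorname{Area}(u).$$
We say that $\mathcal A$ has *finitely many parameters* if, for some $n$, the infimum is unchanged when restricted to compact members of covering dimension at most $n$. This includes minimisation in a component, homotopy classes of maps from a finite complex, and homology classes (Remark VI.1).

**Theorem 1.** *Let $\mathcal A$ be admissible with $0<\beta<\infty$. Assume that $\Sigma$ is a sphere or that $\mathcal A$ has finitely many parameters. Then there are a closed, possibly disconnected Riemann surface $S$, of total genus at most that of $\Sigma$, and a map $\Lambda\in C^0\cap W^{1,2}(S,N)$ such that*

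*i) $\Lambda^*\alpha=0$;*

*ii) $\Lambda$ is weakly conformal;*

*iii) $\operatorname{Area}(\Lambda)=\frac12\int_S|\nabla\Lambda|^2=\beta$;*

*iv) for every open $\omega\subset S$ and every $h\in C^2(N)$ whose support avoids $\Lambda(\partial\omega)$,*
$$\int_\omega\nabla\Lambda\cdot\nabla(X_h\circ\Lambda)=0 .$$

Taking $\omega=\{f>\lambda\}$ gives the conclusion of [R1, Theorem 1] with multiplicity identically one.

**What is not proved.** The statement in [R1] puts no condition on $\mathcal A$ in positive genus, and we have not been able to remove ours. The difficulty is the degeneration of the conformal class. For this step [R1, Section V] refers to the unconstrained theory, but that argument does not transfer.

Indeed, as observed in [PR2] following [Or], Hamiltonian stationary surfaces in $S^5$ can collapse onto a Hopf fibre. Consider the Legendrian tori
$$(x,y)\mapsto (k+2)^{-1/2}\big(e^{ix},\,e^{-i(x+ky)},\,\sqrt k\,e^{iy}\big).$$
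Their areas tend to $4\pi^2$, while every Legendrian map into the limiting fibre is constant. Each torus is an orbit of a group of unitary maps, so the Euler–Lagrange expression of the penalised functional of [R1] is constant on it. The constant is zero because the Reeb flow is isometric. For small enough viscosity parameters, these tori thus have all the properties of the sequences analysed in [R1]. They do not disprove the theorem, but they show that almost criticality does not prevent loss of area. Section VI supplies the additional argument for families with finitely many parameters.

**The proof.** It differs from [R1] in three main ways.

1. We deform by the area itself, at a logarithmically increased speed, following an idea of Cerami [Ce]. This replaces the penalised functional, the entropy condition and the manifold structure of $\mathfrak M$.
2. We move the pole of the angular Hamiltonian of [SW, R2] off the manifold. Almost monotonicity then becomes a pointwise inequality.
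3. We prove strong convergence by comparing orientations across scales, so no integrality argument is needed. Continuity in the scale was used to exclude multiplicity in [PR1], and for blow-ups in [PR2].

The selection of good points, the outline of Lemma IV.1 and the two test Hamiltonians in Proposition IV.1 are taken from [R1, Pi]. The vanishing of fluxes in Section V corresponds to the strengthened stationarity of [PR2].

## II. Notations and preliminaries

### II.1 Heisenberg charts

Let $d$ be the Carnot–Carathéodory distance, with balls $B_r(p)$. Discs in the plane are written $D_r(x)$.

Given $p\in N$ and a unitary identification $H_p\simeq\mathbb C^2$, give the coordinates $(z,t)$, $z=a+ib$, to the image of $\exp_pz$ under the Reeb flow at time $t$. Then $R=\partial_t$ and $g=\alpha^2+g^T$, where $g^T$ is a Kähler metric in normal coordinates. The form $\alpha-dt$ is the primitive of twice the Kähler form that vanishes on radial vectors. Hence
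$$g^T=|dz|^2+O(|z|^2),\qquad J=i+O(|z|^2),\qquad \alpha=dt+a\cdot db-b\cdot da+O(|z|^3).$$
Without the error terms this is the Heisenberg group $\mathbb H^2$.

To *blow up at scale $r$* is to pull back by $\delta_r(z,t)=(rz,r^2t)$ and divide $\alpha$ and $g^T$ by $r^2$. A Hamiltonian $h$ on the blow-up corresponds to $r^2h\circ\delta_r^{-1}$ on $N$. The blow-up is $O(r^2)$-close to $\mathbb H^2$ in every $C^j_{loc}$, uniformly in $p$, so its distance converges locally uniformly to that of $\mathbb H^2$ (see [ABB]). In particular $d(p,\cdot)$ is comparable near $p$ to $\mathfrak r=(|z|^4+4t^2)^{1/4}$.

Fix finitely many vector fields spanning $H$. Let $|h|_j$ be the pointwise sum of the absolute values of the derivatives of $h$ of orders $0,\dots,j$ along them, and put
$$[h]_\ell=|h|_2+\ell\,|h|_3 .$$
There are constants $r_0,K$ and, for $r\le r_0$, cut-off functions $\chi_{p,r}$ in the chart which equal $1$ on $B_r(p)$, have compact support in $B_{Kr}(p)$, and satisfy $|\chi_{p,r}|_j\le Cr^{-j}$.

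In $\mathbb H^2$ we have $\nabla^Ht=-Jz$, so $\operatorname{div}_PX_t=2$. We take $r_0$ so small that $\operatorname{div}_PX_t\ge1$ on $B_{r_0}(p)$ in $N$.

### II.2 Local Hamiltonians

Fix $0<\varepsilon<1/4$. For $u\in\mathfrak M$ let $\nu$ be the induced area measure on $\Sigma$, $d_u$ the induced distance, and $P(x)$ the tangent plane, viewed as an orthogonal projection of $\mathbb R^Q$. Let $\kappa(u)$ be the least $\kappa\ge1$ such that
$$|P(x)-P(y)|^2\le\kappa\, d_u(x,y)\quad\text{for all }x,y,$$
and put $\ell(u)=\varepsilon/\kappa(u)$. These functions are continuous on $\mathfrak M$, because $W^{2,4}\subset C^{1,1/2}$.

On an intrinsic ball of centre $x$ and radius $r\le1/(4\kappa)$, the projection to $P(x)$ multiplies lengths by factors in $[1/2,1]$. By lifting segments, its image contains a disc of radius $r/2$. Thus
$$\nu\{d_u(x,\cdot)<r\}\ge\pi r^2/4\qquad\text{for } r\le 1/(4\kappa).\tag{II.1}$$

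A *local Hamiltonian along $u$* is a smooth function $h$ on $\Sigma\times N$ whose differential in the $\Sigma$ variable vanishes near the graph of $u$. It defines the variation $X_{h(x,\cdot)}(u(x))$, and it remains a local Hamiltonian along all maps uniformly close to $u$. We set
$$\|h\|=\max_x\,[h(x,\cdot)]_{\ell(u)}(u(x)).$$
For example, if $h\in C^\infty(N)$ vanishes near $u(\partial\omega)$, then $1_\omega h$ agrees near the graph with a local Hamiltonian.

Let $\mathbf d(u,u')$ be the sum of $\sup|u-u'|$ and of the supremum, over nonzero $e\in T\Sigma$, of the distance from $du(e)$ to $du'(e)$ in the metric $|d\xi|/|\xi|$ on $\mathbb R^Q\setminus\{0\}$.

**Lemma II.1.** *Let $u_s\in\mathfrak M$ move by local Hamiltonians $h_s$. Its speed for $\mathbf d$ is at most $C\|h_s\|$, and $|\partial_s\log\ell|\le C\varepsilon^{-1/2}\|h_s\|$. If $\|h_s\|\le|\log\ell(u_s)|$ on a bounded interval, then $u_s$ converges in $\mathfrak M$ at the ends of the interval.*

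**Proof of Lemma II.1.** We have $\partial_sdu=B\,du$, where $B(x)$ is the horizontal differential of $X_h$ at $u(x)$. It satisfies $|B|+\ell|\nabla B|\le C\|h\|$ in the induced metric. This gives the first claim, together with
$$|\partial_s\log d_u|\le C\|h\|,\qquad |B(x)-B(y)|\le C\|h\|\,(d_u(x,y)/\ell)^{1/2}.$$
Since $\partial_sP=(1-P)BP+PB^T(1-P)$, each quotient $|P(x)-P(y)|/d_u(x,y)^{1/2}$ changes at a rate at most $C\|h\|\ell^{-1/2}=C\|h\|\varepsilon^{-1/2}\kappa^{1/2}$. This is the second claim.

Under the last hypothesis $\log|\log\ell|$ is Lipschitz in $s$. So $du$ stays bounded and uniformly injective, and $B$ stays bounded in $W^{1,\infty}$. Gronwall's lemma then bounds $du$ and $\partial_sdu$ in $W^{1,4}$. $\square$

### II.3 Almost critical points

We call $u$ *$\varepsilon$-critical* if $|\operatorname{Area}(u)-\beta|\le\varepsilon$ and, for every local Hamiltonian along $u$,
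$$\Big|\int_\Sigma\operatorname{div}_PX_h\,d\nu\Big|\le\frac{\varepsilon}{|\log\ell|}\,\|h\|.\tag{II.2}$$

**Lemma II.2.** *Let $\mathcal S\subset\{|\operatorname{Area}-\beta|\le\varepsilon\}$ be closed and contain no $\varepsilon$-critical point. There is a complete flow on $\mathfrak M$, generated by local Hamiltonians with $\|h\|\le|\log\ell|$, which never increases the area and decreases it at a rate at least $\varepsilon$ on $\mathcal S$. Consequently $\varepsilon$-critical points exist.*

**Proof of Lemma II.2.** At each $u\in\mathcal S$ choose $h$ with $\|h\|<|\log\ell|$ and first variation less than $-\varepsilon$. These inequalities persist near $u$. Off $\mathcal S$ choose $h=0$.

Each choice defines a smooth vector field on the Banach manifold $W^{2,4}(\Sigma,N)$. Glue these fields near $\mathfrak M$ by a locally Lipschitz partition of unity. Locally in $\Sigma$ and in time, a trajectory moves by a time-dependent contact vector field of $N$, so it stays in $\mathfrak M$. The flow is complete by Lemma II.1.

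If no $\varepsilon$-critical point existed, we could take $\mathcal S=\{|\operatorname{Area}-\beta|\le\varepsilon\}$. The flow at time $2$ would send $\{\operatorname{Area}\le\beta+\varepsilon\}$ into $\{\operatorname{Area}\le\beta-\varepsilon\}$, contrary to the definition of $\beta$. $\square$

In Sections III to V, $u_k$ is $\varepsilon_k$-critical, $\varepsilon_k\to0$, and $k$ is large.

## III. The almost monotonicity formula

**Lemma III.1.** *For $0<\sigma\le r\le r_0$ put*
$$\zeta=\sigma^2+\tfrac12|z|^2+it,\qquad h=\chi_{p,r}\arg\zeta .$$
*Then $|h|_j\le C(\sigma+d(p,\cdot))^{-j}$ for $j\le3$, and for every Legendrian plane*
$$\operatorname{div}_PX_h\ge c\,\sigma^{-2}\,1_{B_\sigma(p)}-Cr^{-2}.$$

**Proof of Lemma III.1.** The derivative bounds follow by scaling, and they give the inequality outside $B_r(p)$.

In $\mathbb H^2$ we have $J\nabla^H\zeta=i\nabla^H\zeta$ and $\operatorname{div}_P\nabla^H\zeta=2$. Also $|\nabla^P\zeta|^2=|z|^2$, because $H=P\oplus JP$. Hence $J\nabla^H\arg\zeta=\operatorname{Re}(\nabla^H\zeta/\zeta)$ and
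$$\operatorname{div}_PX_{\arg\zeta}=\operatorname{Re}\Big(\frac2\zeta-\frac{\nabla^P\zeta\cdot\nabla^P\zeta}{\zeta^2}\Big)\ge\frac{2\operatorname{Re}\zeta-|z|^2}{|\zeta|^2}=\frac{2\sigma^2}{|\zeta|^2}.$$
At a point of $N$ where $\sigma+\mathfrak r=\rho$, blowing up at scale $\rho$ shows that this inequality holds with an error $\rho^{-2}O(\rho^2)=O(1)$. $\square$

The next lemma contains everything that Section IV uses about criticality. We omit the index $k$. The constants $C$ and $m_0>0$ depend only on $N$ and $\beta$.

**Lemma III.2.** *There are a Borel set $G\subset\Sigma$ of "good points" and a measure $\tau\ge\nu\llcorner(\Sigma\setminus G)$, with $\tau(\Sigma)\le C\sqrt\varepsilon$, such that the following hold for every open $\omega$ with nonempty boundary.*

**(S)** *If $h\in C^\infty(N)$ vanishes near $u(\partial\omega)$, then $|\int_\omega\operatorname{div}_PX_h\,d\nu|\le\int_\omega[h]_\ell\circ u\,d\tau$.*

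**(U)** *If $x\in G$ and $r\ge\ell$, then $\nu(u^{-1}B_r(u(x)))\le Cr^2$.*

**(L)** *If $x\in G\cap\omega$, then $d(u(x),u(\partial\omega))\le C\nu(\omega)^{1/2}$.*

**(I)** *If $\nu(\omega)\le m_0$ and $u(\partial\omega)\subset B_r(p)$ with $r\ge\ell$, then $\nu(\omega)\le Cr^2+C\tau(\omega)$.*

**Proof of Lemma III.2.** The quantity $\|h\|$ is the sup norm of a continuous vector-valued function on $\Sigma$ which depends linearly on $h$. By (II.2) and the Hahn–Banach and Riesz theorems, (S) holds, also for $\omega=\Sigma$, with a measure $\tau_0$ of mass at most $\varepsilon/|\log\ell|$.

If $\ell\le\sigma\le r\le r_0$ and $u(\partial\omega)$ avoids $B_{Kr}(p)$, Lemma III.1 gives
$$\frac{\nu(\omega\cap u^{-1}B_\sigma(p))}{\sigma^2}\le C\,\frac{\nu(\omega)}{r^2}+C\,\mathcal I(p),\qquad \mathcal I(p)=\int_\Sigma\frac{d\tau_0}{(\ell+d(p,u))^2}.\tag{III.1}$$

Let $G$ be the set of $x$ such that $p=u(x)$ satisfies
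$$\tau_0(u^{-1}B_r(p))\le\frac{\sqrt\varepsilon}{|\log\ell|}\,\nu(u^{-1}B_{5r}(p))\quad\text{for all }r>0 .$$
Vitali's covering lemma gives $\nu(\Sigma\setminus G)\le\sqrt\varepsilon$. Put $\tau=\tau_0+\nu\llcorner(\Sigma\setminus G)$.

For such a $p$ let $\Theta=\sup_{r\ge\ell}r^{-2}\nu(u^{-1}B_r(p))$, which is finite. There are at most $C|\log\ell|$ dyadic scales between $\ell$ and the diameter of $N$, so $\mathcal I(p)\le C\sqrt\varepsilon\,\Theta$. Then (III.1) with $\omega=\Sigma$ and $r=r_0$ gives $\Theta\le C+C\sqrt\varepsilon\,\Theta$. This proves (U), and also $\mathcal I(p)\le C\sqrt\varepsilon$.

For (L), let $\rho=d(u(x),u(\partial\omega))$. The intrinsic ball of radius $\min(\rho,\ell)$ about $x$ lies in $\omega\cap u^{-1}B_\ell(u(x))$. If $\rho\le K\ell$, apply (II.1). Otherwise apply (III.1) with $\sigma=\ell$ and $r=\min(r_0,\rho/K)\ge c\rho$. Its left side is at least $\pi/4$ by (II.1).

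For (I) we may assume $Kr<r_0/2$. The function $h=t\,(1-\chi_{p,r})\chi_{p,r_0}$ satisfies $[h]_\ell\le C$, and $\operatorname{div}_PX_h\ge1$ on $B_{r_0}(p)\setminus B_{Kr}(p)$. If $m_0$ is small, (L) shows that $u(G\cap\omega)\subset B_{r_0}(p)$. By (U), the part of $\omega$ mapped outside this annulus therefore has area at most $Cr^2+\tau(\omega)$. Now apply (S). $\square$

Since $\tau\ge\nu$ off $G$, any function $f$ on $N$ which is $1$-Lipschitz for $d$ satisfies
$$f\circ u=0\ \text{ on }G\cap\omega\quad\Longrightarrow\quad\int_\omega|\nabla(f\circ u)|^2\le\tau(\omega).\tag{III.2}$$

## IV. The limit of the area density

The metric induced by $u_k$ is Hölder continuous, so it has $C^1$ isothermal charts. In these charts $\nu_k=\frac12|\nabla u_k|^2dx$.

### IV.1 Weak limits and blow-ups

We treat limits in $N$ and in $\mathbb H^2$ together. Identify $D_2$ conformally with a disc in $\Sigma$, which may depend on $k$. Let $\lambda_k\equiv1$ or $\lambda_k\to0$, and assume
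$$\nu_k(D_2)\le\min(m_0,C\lambda_k^2),\qquad\tau_k(D_2)+\ell_k^2=o(\lambda_k^2).\tag{IV.1}$$
If $\lambda_k\equiv1$, put $w_k=u_k$ and $f_k=0$. If $\lambda_k\to0$, assume also that
$$u_k(\partial D_{\rho_k})\subset B_{C\lambda_k}(p_k)\quad\text{for some }\rho_k\in[1,2)\text{ and }p_k\in N.\tag{IV.2}$$
By (L), for a large constant $C'$ the function $f_k=(\lambda_k^{-1}d(p_k,u_k)-C')_+$ vanishes on this circle and at the good points inside it. By (III.2), $f_k\to0$ in $W^{1,2}(D_1)$.

In this second case, let $w_k:D_1\to\mathbb R^5$ be $u_k$ read in the blow-up at $p_k$ of scale $\lambda_k$, with the coordinates multiplied by a fixed cut-off equal to $1$ on the ball of radius $C'+2$. The cut-off has no effect where $f_k\le1$.

In both cases, along a subsequence, $w_k\rightharpoonup w$ in $W^{1,2}(D_1)$ and $\lambda_k^{-2}\nu_k\rightharpoonup\mu$ on $D_1$. The map $w$ is Legendrian, and $\frac12|\nabla w|^2dx\le\mu$ for the horizontal norm. We may also assume that the images of $\lambda_k^{-2}\nu_k\llcorner G_k$ under $x\mapsto(x,w_k(x),\text{tangent plane})$ converge to a measure $\mathbf V$. Its first marginal is $\mu$.

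**Lemma IV.1.**

*a) If $D_{2r}(x)\Subset D_1$, then $\mu(D_r(x))+(\operatorname{diam}w(D_r(x)))^2\le C\int_{D_{2r}(x)}|\nabla w|^2$. In particular $w$ is continuous and $\mu\le C|\nabla w|^2dx$.*

*b) $\mathbf V$ lies over the graph of $w$, and $w_*\mu(B_r)\le Cr^2$ for every ball.*

*c) If $\omega\Subset D_1$ is open and the support of $h\in C_c^\infty$ avoids $w(\partial\omega)$, then $\int_{\{x\in\omega\}}\operatorname{div}_PX_h\,d\mathbf V=0$.*

**Proof of Lemma IV.1.** Call a circle *regular* if $w$ is a horizontal $W^{1,2}$ curve on it and, along a subsequence, $w_k\to w$ and $f_k\to0$ uniformly on it. By Fatou's lemma, almost every circle with a given centre is regular. Finitely many can be chosen successively with a common subsequence.

Let $\Delta$ be a disc with regular boundary, and let $\eta=\operatorname{diam}w(\partial\Delta)$. Along the subsequence, (I) gives $\limsup\lambda_k^{-2}\nu_k(\Delta)\le C\eta^2$. By (L), the function
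$$\lambda_k^{-1}\big(d(u_k,u_k(\partial\Delta))-C\nu_k(\Delta)^{1/2}\big)_+$$
vanishes on $\partial\Delta$ and on $G_k\cap\Delta$. By (III.2) it tends to $0$ in $W^{1,2}(\Delta)$. So the essential image $w(\Delta)$, and the support of $\mathbf V$ over $\Delta$, both lie within $C\eta$ of $w(\partial\Delta)$.

By Fubini's theorem we can choose $D_r(x)\subset\Delta\subset D_{2r}(x)$ with $\eta^2\le C\int_{D_{2r}(x)}|\nabla w|^2$. This proves a) and the first part of b). The second part follows from (U).

For c), cover the compact set $\omega\cap w^{-1}(\operatorname{supp}h)$ by finitely many discs compactly contained in $\omega$ with regular boundaries. Apply (S) on their union, to the Hamiltonian on $N$ corresponding to $h$. The error is $O(\tau_k(D_2))=o(\lambda_k^2)$. $\square$

### IV.2 Strong convergence

**Lemma IV.2.** *Fix a disc $D$ and two round annuli in it. Let $F\in C^0\cap W^{1,2}(D)$ be nonnegative, with $\int_{\{F<r\}}|\nabla F|^2\le C_0r^2$ for all $r\ge s>0$. Suppose that $\min F\le s$ on each concentric circle of the first annulus, and $\max F\ge s'$ on each concentric circle of the second. Then $s'\le Cs$, where $C$ depends only on $C_0$, $D$ and the annuli.*

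**Proof of Lemma IV.2.** Suppose $T=\log(s'/s)>0$, and let $f$ be $\log(F/s)$ truncated to $[0,T]$. Summing over dyadic values of $F$ gives $\int|\nabla f|^2\le C(1+T)$. By the Sobolev inequality on circles and the Poincaré inequality on $D$, both $0$ and $T$ lie within $C\|\nabla f\|_{L^2}$ of the mean of $f$. Hence $T^2\le C(1+T)$. $\square$

We shall use Stoïlow's theorem (see [LP]): *a continuous open map from a plane domain to the plane, with totally disconnected fibres, is a homeomorphism followed by a holomorphic function.*

**Proposition IV.1.** *If $\nu_k(D_2)\le m_0$, then a subsequence of $u_k$ converges strongly in $W^{1,2}_{loc}(D_1)$ to a continuous map $u$.*

**Proof of Proposition IV.1.** Lemma IV.1 with $\lambda_k\equiv1$ gives a continuous weak limit $u$, and $\nu_k\rightharpoonup\theta\,dx$. It suffices to show that $\theta\le\frac12|\nabla u|^2$ almost everywhere. Let $x_0$ be a Lebesgue point of $\theta$, and of $\nabla u$ in $L^2$, at which $u$ is approximately differentiable. Assume $\theta(x_0)>0$. Put $p=u(x_0)$ and $L=du(x_0)$.

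*Step 1: the tangent planes align.* By Lemma IV.1 a), $u(D_r(x_0))\subset B_{Cr}(p)$ for small $r$. Dilate the domain about $x_0$ by $1/r_k$, where $r_k\to0$ slowly along a diagonal subsequence. Then (IV.1) and (IV.2) hold with $\lambda_k=r_k$ and $p_k=p$, and the limit satisfies $\mu=\theta(x_0)dx$ and $z\circ w=L$.

Since $w$ is Legendrian, the image of $L$ is isotropic and $t\circ w$ is a constant $t_0$. Choose the frame at $p$ so that $L$ takes values in $\{b=0\}=\mathbb R^2$ and $\det L\ge0$. By Lemma IV.1 b), $w_*\mu$ does not charge a horizontal segment. Therefore $\det L>0$.

Test Lemma IV.1 c) with
$$h=\xi(a)\,(t-t_0+a\cdot b),\qquad 0\le\xi\in C_c^\infty(L(D_1)),$$
cut off far from the image of $w$. The second factor vanishes on that image, and so does its horizontal differential $2b\cdot da$. Hence $\operatorname{div}_PX_h=2\xi\,|\nabla^Pb|^2$ there. It follows that $P=\mathbb R^2$ for $\mathbf V$-almost every plane.

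Extend the frame at $p$ to a unitary frame $e_1,e_2$ near $p$. Let $\Omega$ be a 2-form on $N$ of norm at most one, equal to $e^1\wedge e^2$ near $p$. Write $u_k^*\Omega=\gamma_k\nu_k$, where $\gamma_k$ is continuous and $|\gamma_k|\le1$. Put $\mathcal E_k=\tau_k+(1-|\gamma_k|)\nu_k$. By the above and the weak continuity of Jacobians,
$$\mathcal E_k(D_{1/2})=o(r_k^2),\qquad r_k^{-2}\gamma_k\nu_k\rightharpoonup\det L\,dx.\tag{IV.3}$$

We claim that $\theta(x_0)\le\det L$. As $\det L\le\frac12|L|^2$, this will finish the proof. Suppose the claim is false.

*Step 2: a scale at which the orientations cancel.* By (IV.3), the set $D_{1/4}\cap\{\gamma_k<0\}$ has area at least $cr_k^2$. By Besicovitch's covering theorem, it contains a good point $x_k$ such that
$$\mathcal E_k(D_\rho(x_k))\le\eta_k\,\nu_k(D_\rho(x_k))\quad\text{for all }\rho\le1/4,\qquad\text{where }\eta_k\to0.\tag{IV.4}$$
Letting $\rho\to0$ shows that $\gamma_k(x_k)\to-1$.

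The integral $\int(1-|x-x_k|/\rho)_+\gamma_k\,d\nu_k$ is negative for small $\rho$. By (IV.3) it is positive for $\rho=1/24$. Choose a radius at which it vanishes, and rescale the domain so that this disc becomes $D_{1/2}$. Then (IV.4) holds for the discs $D_\rho$ with $\rho\le3$, and
$$\int(1-2|x|)_+\,\gamma_k\,d\nu_k=0.\tag{IV.5}$$

Now put $p_k=u_k(0)$ and $\lambda_k^2=\nu_k(D_{3/4})$, so that $p_k\to p$ and $\lambda_k\to0$. We check (IV.1) and (IV.2).

Some circle of radius between $1/2$ and $3/4$ has induced length at most $C\lambda_k$. If $\kappa_k\lambda_k$ were small, (II.1) would show that the disc it bounds has intrinsic diameter at most $C\lambda_k$. Then $|\gamma_k|$ would be close to $1$ throughout $D_{1/2}$, contradicting (IV.5). Thus $\lambda_k\ge c/\kappa_k$, and so $\ell_k=o(\lambda_k)$.

Next let $F=d(p_k,u_k)$. By (L), $\min_{\partial D_\rho}F\le C\lambda_k$ for $\rho\le3/4$. By (I) and (IV.4),
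$$\max_{\partial D_\rho}F\ge c\,\nu_k(D_2)^{1/2}-\ell_k\qquad\text{for }2\le\rho\le3 .$$
By (U), Lemma IV.2 applies and gives $\nu_k(D_2)\le C\lambda_k^2$. With (IV.4) this proves (IV.1). Finally, (IV.2) follows from (L) and the choice of a circle of length at most $C\lambda_k$.

*Step 3: the limit at this scale cannot exist.* Take the limits $w,\mu,\mathbf V$ at this scale, using the frames $e_i(p_k)$. Since $\mu(\overline{D}_{3/4})\ge1$, the map $w$ is not constant. By (IV.4), $P=\mathbb R^2$ for $\mathbf V$-almost every plane, and $b\circ w$ is constant. So $w$ takes values in a horizontal plane on which $a$ is an isometric coordinate. The map $v=a\circ w:D_1\to\mathbb R^2$ is then continuous and nonconstant, and
$$\int_{\{|v-q|<r\}}|\nabla v|^2\le Cr^2\qquad\text{for all }q\text{ and }r.$$

Its fibres are totally disconnected. Otherwise some fibre $v^{-1}(q)$ would meet every circle of a small annulus, and Lemma IV.2 would fail for $F=|v-q|$ as $s\to0$.

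The map $v$ is also open. Any point $x$ has arbitrarily small neighbourhoods $\omega$ with $v(x)\notin v(\partial\omega)$. Let $\Delta$ be a disc about $v(x)$ avoiding $v(\partial\omega)$. For $Y\in C_c^\infty(\Delta,\mathbb R^2)$, Lemma IV.1 c) with $h=b\cdot Y(a)$, cut off as before, gives
$$\int_\omega(\operatorname{div}Y)\circ v\,d\mu=0 .$$
Hence $v_*(\mu\llcorner\omega)$ is a multiple of Lebesgue measure on $\Delta$. The multiple is positive because $v$ is not constant near $x$. Therefore $\Delta\subset v(\overline\omega)$.

By Stoïlow's theorem, all local degrees of $v$ are nonzero and have the same sign. For almost every $\rho$ the curve $v(\partial D_\rho)$ is rectifiable and
$$\int_{D_\rho}\det\nabla v=\int_{\mathbb R^2}\deg(v,D_\rho,q)\,dq .$$
These integrals are thus nonzero and of one sign. But (IV.5) and the weak continuity of Jacobians give $\int(1-2|x|)_+\det\nabla v=0$. This is a contradiction. $\square$

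## V. Proof of Theorem 1 for the sphere

### V.1 Fluxes

A *domain* is the interior of a compact connected $C^1$ subsurface of $\Sigma$. Consider, along a subsequence, domains $\omega_k$ with a fixed number of boundary curves, such that the varifolds of $u_k|_{\omega_k}$ converge to some $\mathbf v$. Let $O\subset N$ be open. Assume that the image of each boundary curve either stays outside $O$ or converges to a point, and let $Z$ be the set of these limit points in $O$.

Write $\delta\mathbf v(h)=\int\operatorname{div}_PX_h\,d\mathbf v$. By (U), $|\mathbf v|(B_r)\le Cr^2$ for all balls. By (S), $\delta\mathbf v$ vanishes on $C_c^\infty(O\setminus Z)$. If $h(p)=0$, then $|h\chi_{p,r}|_2\le C/r$, so $\delta\mathbf v(h\chi_{p,r})=O(r)$. It follows that there are numbers $\phi_p$, the *fluxes*, such that
$$\delta\mathbf v(h)=\sum_{p\in Z}\phi_p\,h(p)\qquad\text{for all }h\in C_c^\infty(O).\tag{V.1}$$
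We call the sequence $(u_k)$ *balanced* if all fluxes obtained in this way vanish.

**Lemma V.1.** *If $\Sigma$ is a sphere, then $(u_k)$ is balanced.*

**Proof of Lemma V.1.** Fix $p\in Z$ and a small $r$. The function $\chi_{p,r}$ is constant near the image of each boundary curve. Each curve bounds its own disc in $\Sigma\setminus\omega_k$. Extending by the corresponding constant over each disc gives a local Hamiltonian of bounded norm. Constants contribute nothing to the first variation, so (II.2) gives $\phi_p=0$. $\square$

### V.2 Bubbles and necks

We now show, in any genus, that a balanced sequence yields the conclusion of Theorem 1.

Let $S$ be a closed Riemann surface and $E\subset S$ a finite set. Suppose that subsets exhausting $S\setminus E$ are embedded in $\Sigma$, and that the complex structures induced by $u_k$ converge smoothly on compact sets to that of $S$.

**Lemma V.2.** *After enlarging $E$ and passing to a subsequence, $u_k\to\Lambda$ in $W^{1,2}_{loc}(S\setminus E)$, where $\Lambda\in C^0\cap W^{1,2}(S,N)$ satisfies i), ii) and iv). There are radii $\rho_k$, tending to $0$ as slowly as we wish, such that:*

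- *the area of $u_k$ on $S\setminus\bigcup_{e\in E}D_{\rho_k}(e)$ tends to $\operatorname{Area}(\Lambda)$;*
- *the curves $u_k(\partial D_{\rho_k}(e))$ have lengths tending to $0$;*
- *the annuli $D_{\rho_k}(e)\setminus D_{\rho_k^2}(e)$ have areas tending to $0$ and moduli tending to $\infty$.*

**Proof of Lemma V.2.** Add to $E$ the atoms of mass at least $m_0$ of a weak limit of $\nu_k$. Near any other point, Proposition IV.1 applies in converging holomorphic charts. This gives the strong convergence, hence i) and ii), and continuity off $E$. As $\Lambda$ is bounded and has finite energy, it lies in $W^{1,2}(S)$. The radii are obtained by a diagonal argument and Fubini's theorem.

Let $\omega$ be the annulus between two small regular circles about $e\in E$ whose images are short. As in Lemma IV.1, (L) and (III.2) show that $\Lambda(\omega)$ lies within $C\operatorname{Area}(\Lambda|_\omega)^{1/2}$ of these two images. Being connected, it has small diameter. So $\Lambda$ is continuous at $e$.

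For iv) we may assume that $h$ is smooth. Choose a smooth open set $\omega'$ with $\omega\cap\Lambda^{-1}(\operatorname{supp}h)\subset\omega'\Subset\omega$, whose boundary avoids $E$ and along which a subsequence converges uniformly. Remove the discs $\overline D_{\rho_k}(e)$ from a component of $\omega'$. The varifolds of the resulting domains converge to that of $\Lambda$ on this component. Now (V.1), with zero fluxes and $O$ a small neighbourhood of $\operatorname{supp}h$, gives iv). $\square$

A *piece* is a sequence of planar domains $\omega_k$ with a fixed positive number of boundary curves, such that:

- the images of these curves have lengths tending to $0$;
- the curves have disjoint collars in $\omega_k$, with areas tending to $0$ and moduli tending to $\infty$.

**Lemma V.3.** *If $\omega_k$ is a piece and $\nu_k(\omega_k)\to m$, then $m$ is a finite sum of areas of maps in $C^0\cap W^{1,2}(S^2,N)$ satisfying i), ii) and iv).*

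**Proof of Lemma V.3.** Suppose $m>0$. We first bound $m$ from below. The limit varifold $\mathbf v$ has no atoms, and $\delta\mathbf v=0$ on $N$ by (V.1). Choose $p\notin Z$ in its support. It is a limit of images of good points, so (L), applied to $\omega_k\cap u_k^{-1}B_{\sigma/2}(p)$, gives $|\mathbf v|(B_\sigma(p))\ge c\sigma^2$ for small $\sigma$. Lemma III.1 with $r=r_0$ then gives $m\ge m_1$, where $m_1>0$ depends only on $N$ and $\beta$.

By uniformisation, embed $\overline\omega_k$ conformally in $S^2$. By Hersch's lemma [He], a finite measure on $S^2$ without atoms has a Möbius image with barycentre $0$. Normalise $\nu_k\llcorner\omega_k$ in this way. Every atom of its weak limit then has mass at most $m/2$.

Cut each collar into two halves of equal modulus. The half away from the boundary has modulus tending to infinity, so one of its complementary components in $S^2$ shrinks to a point. This cannot be the component carrying the mass $m-o(1)$. Hence each component of $S^2\setminus\omega_k$ shrinks to a point, together with the adjacent half-collar.

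Apply Lemma V.2 on $S^2$, with these points in $E$. Choose $\rho_k$ so that the shrinking sets lie in the discs $D_{\rho_k^2}(e)$. Then $m$ is the sum of $\operatorname{Area}(\Lambda)$ and of the limiting areas of the pieces $\omega_k\cap D_{\rho_k}(e)$. Each of these is at most $m/2$. Repeat the argument on them. The process stops, since a limiting area below $m_1$ is zero. $\square$

Finally we use Deligne–Mumford compactness for $\Sigma$ with three marked points [Hu, Chapter IV], in the following form. *Any sequence of complex structures on $\Sigma$ has a subsequence converging to some $(S,E)$ in the sense described before Lemma V.2, where $S$ has total genus at most that of $\Sigma$. When small discs about $E$ are removed from $S$, the complement in $\Sigma$ of what remains is a union of discs and annuli.*

Apply Lemma V.2 to this limit. The complementary discs and annuli are pieces, so Lemma V.3 accounts for their area by finitely many spheres. The disjoint union of $S$ and these spheres satisfies i)–iv). With Lemmas II.2 and V.1, this proves Theorem 1 for the sphere. $\square$

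## VI. The proof of Theorem 1 in positive genus

Let $\mathcal A$ have finitely many parameters, with dimension bound $n$. It remains to find a balanced sequence. We show that a nonzero flux creates arbitrarily many unstable directions, which an $n$-dimensional family can avoid. Whether an index bound restores compactness is asked in [PR2].

Call $u$ *$M$-unstable* if there are a domain $\omega\ne\Sigma$ and $h_0,\dots,h_n\in C^\infty(N)$ such that:

- $\|h_i\|_{C^5}\le M$, and the supports are at Euclidean distance at least $1/M$ from $u(\partial\omega)$;
- if $\psi_v$ is the time-one flow of $X_{\sum v_ih_i}$, the Hessian of $v\mapsto\operatorname{Area}(\psi_v\circ u|_\omega)$ at $0\in\mathbb R^{n+1}$ is at most $-\mathrm{Id}$.

**Lemma VI.1.** *If $(u_k)$ is not balanced, then for some $M$ infinitely many $u_k$ are $M$-unstable.*

**Proof of Lemma VI.1.** Let $\phi=\phi_p\ne0$ in (V.1). It suffices to find, in every punctured ball about $p$, a compactly supported Hamiltonian along whose flow the area of $\mathbf v$ has negative second derivative. We can then take $n+1$ of them with disjoint supports, normalise them, and use the varifold convergence.

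Both (V.1) and the bound $|\mathbf v|(B_r)\le Cr^2$ are preserved by blow-up, and second derivatives of the area pass to the limit. So we may work in $\mathbb H^2$, with $p=0$.

Let $\mathcal Q(h,h')$ be the mixed second derivative of the area when we apply first the flow of $X_{h'}$ and then that of $X_h$. This form is bilinear, and $\mathcal Q(h',h)-\mathcal Q(h,h')$ is the first variation along $[X_h,X_{h'}]$.

For $c\in\mathbb C^2$, the Hamiltonian $\langle Jz,c\rangle$ generates the Killing field $c\cdot\partial_z+\langle Jz,c\rangle\partial_t$. The bracket of the fields associated with $c$ and $c'$ is $2\langle Jc,c'\rangle R$. For unit vectors $c_j$ put
$$h_j=\chi(4^j\mathfrak r)\,\langle Jz,c_j\rangle,$$
where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

Scaling and the mass bound give $|\mathcal Q(h_j,h_j)|\le C$. If $i<j$, then $X_{h_i}$ is Killing near the support of $h_j$, so $\mathcal Q(h_i,h_j)=0$. By (V.1) it follows that $\mathcal Q(h_j,h_i)=\phi\,\langle Jc_i,c_j\rangle$.

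Let $c_1,\dots,c_{4q}$ be the unit steps around a square of side $q$ in a complex line. Their sum is zero, so $h=\sum h_j$ vanishes near $0$. The sum $\sum_{i<j}\langle Jc_i,c_j\rangle$ is twice the signed area of the square. With the appropriate orientation,
$$\mathcal Q(h,h)\le4Cq-2|\phi|q^2,$$
which is negative for large $q$. $\square$

Given data $(\omega,h_i)$ as in the definition of instability, define $\Psi_v:\mathfrak M\to\mathfrak M$ by
$$\Psi_vu=\psi_{\xi(u)v}\circ u\ \text{ on }\omega,\qquad\Psi_vu=u\ \text{ elsewhere}.$$
Here $\xi(u)\in[0,1]$ is a continuous function of the distance from $u(\partial\omega)$ to the supports, equal to $0$ below $1/(4M)$ and to $1$ above $1/(2M)$. The map $\Psi_v$ is a homeomorphism with inverse $\Psi_{-v}$. The next lemma, a version of Klee's trick [Kl], allows $v$ to depend on $u$.

**Lemma VI.2.** *Let $A\subset\mathfrak M$ be compact, let $\Psi^1,\dots,\Psi^l$ be of this form, and let $v_j:A\to\mathbb R^{n+1}$ be continuous. After an arbitrarily small uniform change of the $v_j$, the map*
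$$u\mapsto\Psi^l_{v_l(u)}\cdots\Psi^1_{v_1(u)}u$$
*agrees on $A$, up to reparametrisations of $\Sigma$, with the end of an isotopy of $\mathfrak M$.*

**Proof of Lemma VI.2.** We record the components $v_{ij}$ of $v_j$ in the parametrisation. Choose distinct points $x_{ij}\notin\overline\omega_j$ lying on none of the boundaries $\partial\omega_1,\dots,\partial\omega_l$. Put $y_{ij}(u)=\log|du(x_{ij})|$, for a fixed metric on $\Sigma$.

By the Stone–Weierstrass theorem, we may assume that each $v_{ij}$ is a polynomial in the values of $u$ at finitely many other points. Choose disjoint discs about the $x_{ij}$ which avoid these points and all the boundaries. In each disc choose a compactly supported vector field equal to the Euler field near the centre.

First reparametrise $u$ by the flows of these fields for the times $Tv_{ij}(u)$, with $T$ large. This preserves the $v_{ij}$ and adds $Tv_{ij}$ to $y_{ij}$. Then apply $u\mapsto\Psi^j_{y_j(u)/T}\,u$ for $j=1,\dots,l$. The $j$-th of these maps preserves $y_j=(y_{ij})_i$.

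Each map preserves its own parameter, so it is a homeomorphism, and scaling the parameter gives an isotopy to the identity. The $\Psi^j_v$ commute with the reparametrisations, and for bounded $v$ they change every $y_{ij}$ by a bounded amount. By induction on $j$, the parameters used on $A$ are $v_j+O(1/T)$. $\square$

**Remark VI.1.** Such reparametrisations can give prescribed values to any finite number of the functions $y_{ij}$. Hence any map from a finite complex to $\mathfrak M$ is homotopic, without change of areas, to an embedding. Families defined by homotopy or homology classes therefore have finitely many parameters.

The last step is a second-order deformation of the kind used by Fang and Ghoussoub [FG].

**Lemma VI.3.** *For every $\varepsilon$ and $M$ there is an $\varepsilon$-critical point which is not $M$-unstable.*

**Proof of Lemma VI.3.** Suppose that every point of the set $\mathcal K$ of $\varepsilon$-critical points is $M$-unstable. By the uniform bounds in the definition there is $\rho_0>0$ with the following property. If $\Psi$ is associated with $u\in\mathcal K$ and $\mathbf d(u,u')\le\rho_0$, then $v\mapsto\operatorname{Area}(\Psi_vu')$ has Hessian at most $-\frac12\mathrm{Id}$ on $\{|v|\le\rho_0\}$.

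Fix $\rho>0$ small in terms of $\rho_0,\varepsilon,M,n$. Let $A\in\mathcal A$ be compact, of dimension at most $n$, with $\beta_A=\max_A\operatorname{Area}\le\beta+\varepsilon$. Put $L_A=\max_A|\log\ell|$.

Apply Lemma II.2 to
$$\mathcal S=\{|\operatorname{Area}-\beta|\le\varepsilon,\ \mathbf d(\cdot,\mathcal K)\ge\rho\},$$
and let $A_1$ be the image of $A$ at time $\rho/L_A$. By Lemma II.1, points move by at most $C\rho$ and $|\log\ell|$ grows by at most $1$. So each point of $A_1$ either has area at most $\beta_A-\varepsilon\rho/L_A$, or lies in the compact set $A_2=A_1\cap\{\mathbf d(\cdot,\mathcal K)\le C\rho\}$.

We use two facts about a compact metric space of dimension at most $n$ [HW]. Every open cover has a finite refinement of multiplicity at most $n+1$. Every continuous map to $\mathbb R^{n+1}$ is a uniform limit of maps omitting $0$.

By the first fact there are continuous functions $\theta_1,\dots,\theta_l:A_1\to[0,1]$ such that:

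- $\max_j\theta_j=1$ on $A_2$;
- at most $n+1$ of them are nonzero at any point;
- each $\theta_j$ is supported within $2C\rho$ of one point of $\mathcal K$.

Let $\Psi^j$ be the deformation associated with that point. For $u\in A_1$ define successively
$$u^0=u,\qquad u^j=\Psi^j_{\rho\,\theta_j(u)e_j(u)}\,u^{j-1}.$$
Here $e_j:A_1\to S^n$ is continuous, and its scalar product with the gradient of $v\mapsto\operatorname{Area}(\Psi^j_vu^{j-1})$ at $0$ is at most $\eta$. By the second fact such a map exists for any $\eta>0$: normalise a nonvanishing approximation of minus the gradient.

Each point moves at most $n+1$ times, each time by at most $C(M,n)\rho$. So the Hessian bound applies at every move, and
$$\operatorname{Area}(u^j)\le\operatorname{Area}(u^{j-1})+\rho\eta-\tfrac14\rho^2\theta_j(u)^2 .$$
Taking $\eta$ small and using Lemmas VI.2 and II.1, we obtain $A'\in\mathcal A$, homeomorphic to $A$, with
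$$\beta_{A'}\le\beta_A-\tfrac12\min\big(\varepsilon\rho/L_A,\ \rho^2/4\big),\qquad L_{A'}\le L_A+2 .$$
Since the harmonic series diverges, iteration produces a member of $\mathcal A$ whose maximal area is below $\beta$. This is a contradiction. $\square$

For large $k$, choose $u_k$ to be $1/k$-critical and not $k$-unstable. By Lemma VI.1 this sequence is balanced, and Section V.2 completes the proof of Theorem 1. $\square$

## References

[ABB] A. Agrachev, D. Barilari, U. Boscain, *A Comprehensive Introduction to Sub-Riemannian Geometry*, Cambridge University Press, 2020.

[Ce] G. Cerami, Un criterio di esistenza per i punti critici su varietà illimitate, *Istit. Lombardo Accad. Sci. Lett. Rend. A* 112 (1978).

[FG] G. Fang, N. Ghoussoub, Morse-type information on Palais–Smale sequences obtained by min-max principles, *Comm. Pure Appl. Math.* 47 (1994).

[He] J. Hersch, Quatre propriétés isopérimétriques de membranes sphériques homogènes, *C. R. Acad. Sci. Paris* 270 (1970).

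[Hu] C. Hummel, *Gromov's Compactness Theorem for Pseudo-holomorphic Curves*, Birkhäuser, 1997.

[HW] W. Hurewicz, H. Wallman, *Dimension Theory*, Princeton University Press, 1941.

[Kl] V. Klee, Some topological properties of convex sets, *Trans. Amer. Math. Soc.* 78 (1955).

[LP] R. Luisto, P. Pankka, Stoïlow's theorem revisited, *Expo. Math.* 38 (2020).

[Oh] Y.-G. Oh, Volume minimization of Lagrangian submanifolds under Hamiltonian deformations, *Math. Z.* 212 (1993).

[Or] G. Orriols, Existence and partial regularity of Legendrian area-minimizing currents, arXiv:2406.09378.

[Pi] A. Pigati, The viscosity method for min-max free boundary minimal surfaces, *Arch. Ration. Mech. Anal.* 244 (2022).

[PR1] A. Pigati, T. Rivière, A proof of the multiplicity 1 conjecture for min-max minimal surfaces in arbitrary codimension, *Duke Math. J.* 169 (2020).

[PR2] A. Pigati, T. Rivière, A variational theory for the area of Legendrian surfaces, arXiv:2405.06955.

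[R1] T. Rivière, Area variations under Legendrian constraint, arXiv:2306.10633.

[R2] T. Rivière, Almost monotonicity formula for H-minimal Legendrian surfaces in the Heisenberg group, arXiv:2108.09685.

[R3] T. Rivière, A viscosity method in the min-max theory of minimal surfaces, *Publ. Math. IHÉS* 126 (2017).

[SW] R. Schoen, J. Wolfson, Minimizing area among Lagrangian surfaces: the mapping problem, *J. Differential Geom.* 58 (2001).
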